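# Exact Matching: Approximation Schemes for General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *Exact Matching* (EM) problem asks whether a graph with red and blue edges has a perfect matching with exactly $k$ red edges. It has a randomized polynomial time algorithm, but on general graphs no deterministic polynomial or quasi-polynomial time algorithm is known. El Maalouly proposed to keep the matching perfect and to relax the number of red edges. On bipartite graphs he obtained between $0.5k$ and $1.5k$ red edges.

We give two deterministic approximation schemes for this relaxation. Both work on all graphs and never exceed $k$. The first finds a perfect matching with at least $(1-\varepsilon)k$ red edges in time $n^{\mathrm{poly}(\log k/\varepsilon)}$. The second runs in polynomial time for fixed $\varepsilon$ and finds at least $k-\varepsilon\nu$ red edges, where $\nu\le n/2$ is the size of a largest red matching. The main tool is a structural result: if parts of an alternating cycle cannot be flipped on their own after a small repair, then the cycle is separated by cuts that every nearby perfect matching crosses only a few times on average.

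## 1 Introduction

Exact Matching is a standard test case for whether randomness can be removed from efficient algorithms. It was posed by Papadimitriou and Yannakakis [14].

> **Exact Matching (EM)**
>
> **Input:** A graph $G$ on $n$ vertices with red and blue edges, and an integer $k$.
>
> **Task:** Decide whether some perfect matching of $G$ has exactly $k$ red edges.

Mulmuley, Vazirani and Vazirani [13] placed the problem in **RP**. Whether it lies in **P** is open. We study how close to $k$ a deterministic algorithm can get when it must output a perfect matching. We write $r(F)$ for the number of red edges in an edge set $F$.

### 1.1 Prior Work

**Exact algorithms.** Deterministic polynomial time algorithms are known for planar graphs [16], for graphs of bounded independence number [6], and for several other dense classes [5]. A recent preprint of Du [1] announces one for all bipartite graphs. For general graphs, Goel [7] derives the deterministic time bound $2^{2^{O(\sqrt{\log n}\log\log n)}}$ from recently announced lower bounds for the permanent. This bound exceeds every quasi-polynomial. We use neither of these two results.

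**Approximation.** Yuster [16] showed how to get exactly $k$ red edges if two vertices may stay uncovered. For perfect matchings, El Maalouly [4] achieved $0.5k\le r(M)\le 1.5k$ in polynomial time and asked for a smaller violation, ideally $o(k)$. Dürr, El Maalouly and Wulf [2] achieved $k/3\le r(M)\le k$. Both results need a bipartite graph, where alternating cycles are the cycles of a digraph. For general graphs we know of no earlier deterministic constant factor guarantee, even in quasi-polynomial time.

### 1.2 Our contribution

We remove the bipartiteness assumption and make the violation one-sided and arbitrarily small. Throughout, $\varepsilon\in(0,1)$ is rational.

**Theorem 1.** *There is a deterministic algorithm that, given $\varepsilon$ and a "Yes" instance of EM on any graph, outputs a perfect matching $M$ with $(1-\varepsilon)k\le r(M)\le k$ in time $n^{\mathrm{poly}(\log(k+2)/\varepsilon)}$.*

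In particular, for every constant $c$, the violation $k/\log^c k=o(k)$ is achievable in quasi-polynomial time. In polynomial time we get an additive guarantee.

**Theorem 2.** *There is a deterministic algorithm that, given $\varepsilon$ and a "Yes" instance of EM on any graph, outputs a perfect matching $M$ with $k-\varepsilon\nu\le r(M)\le k$ in time $n^{\mathrm{poly}(1/\varepsilon)}$. Here $\nu\le n/2$ is the maximum size of a matching consisting of red edges.*

This is a polynomial time approximation scheme whenever $k=\Omega(\nu)$, for example when $k=\Omega(n)$. Theorem 1 also extends to weights written in binary.

**Corollary 3.** *Suppose a graph with positive integer edge weights has a perfect matching of a given weight $W$. Then a perfect matching $M$ with $|w(M)-W|\le\varepsilon W$ can be found deterministically in time $n^{\mathrm{poly}(\log n/\varepsilon)}$ times a polynomial in the input length.*

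Like the algorithm of [4], ours start with few red edges and add more in small steps. When no step is available, they find cuts that a solution crosses rarely, guess the crossing edges, and start again. The steps in [4] come from a Bellman–Ford computation, which does not apply to general graphs. We replace it by the following result, where $d(M,L)$ counts the red edges in the symmetric difference of $M$ and $L$.

**Proposition 4.** *Let $M$ be a perfect matching, let $0<\eta\le 1/4$, and let $\Lambda\ge4$ be a power of two. In deterministic time $n^{\mathrm{poly}(\log\Lambda/\eta)}$ one can compute a list of perfect matchings with the following property. If a perfect matching $L$ satisfies $d(M,L)\le\Lambda$ and $r(L)-r(M)>\eta\, d(M,L)$, then some $L'$ in the list satisfies $r(M)<r(L')\le r(M)+d(M,L)$.*

Several ingredients come from earlier work. Flipping part of an alternating cycle is the idea behind [16]. The view that a stuck local search exposes a rigid structure appears in [2]. Our cuts are built from Edmonds' algorithm [3] and from ball growing in the style of [11]. The minimax and sampling argument in Lemma 9 follows Moran and Yehudayoff [12].

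### 1.3 Organization of the paper

Section 2 fixes notation. Section 3 constructs the cuts. Section 4 proves the results above, and Section 5 discusses what remains open.

## 2 Preliminaries

We abbreviate perfect matching as PM and denote symmetric difference by $\oplus$. For edge sets $F,F'$ let
$$d(F,F')=r(F\oplus F'),\qquad \operatorname{gap}(F)=\min\{d(F,L): L\text{ is a PM}\}.$$
Since $d(F,L)$ is an affine function of $L$, the gap and a PM attaining it can be computed in polynomial time [3]. A PM with a prescribed set of red edges can also be found in polynomial time, if there is one. Hence EM can be solved in time $n^{O(k+1)}$.

An edge *leaves* a vertex set if exactly one of its ends lies in the set. We write $F[Y]$ for the edges of $F$ with both ends in $Y$. The *holes* of a matching are its uncovered vertices.

Let $M$ be a PM and $C$ an $M$-alternating cycle. An *arc* is a path in $C$ with at least one edge. The *gain* of an arc or cycle $P$ is $g(P)=r(M\oplus P)-r(M)$. A *segment* is an arc whose first and last edges are in $M$. If $Q$ is a segment, then $M\oplus Q$ is a matching whose holes are the two ends of $Q$.

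For a matching $N$ we define edge costs $c_N\ge0$. Edges of $N$ cost $0$. Any other edge $e$ costs $r(e)$, plus $1/2$ for each end of $e$ covered by a red edge of $N$. Then
$$c_N(L)\le d(N,L)\ \text{ for every matching }L,\text{ with equality if }L\text{ is perfect.}\tag{1}$$

For $\phi:V\to[0,1]$ let $\operatorname{var}_\phi(F)=\sum_{ab\in F}|\phi(a)-\phi(b)|$. If $s$ is uniform in an interval of length $\ell$, then the expected number of edges of $F$ leaving the *level set* $\{\phi>s\}$ is at most $\operatorname{var}_\phi(F)/\ell$.

We will solve linear systems that consist of polynomially many explicit inequalities and one inequality $\sum_{e\in L}z_e\le a+b\,d(N,L)$ for each PM $L$. Their separation problem is a weighted perfect matching problem, so the ellipsoid method solves them in polynomial time [8].

Randomness is used only in the analysis. All constants hidden by $O(\cdot)$ are absolute.

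## 3 Cuts with Few Crossing Edges

**Definition 5.** Let $M$ be a PM and $C$ an $M$-alternating cycle. Two vertices of $C$ are *$D$-distant* if one of the two arcs $P$ between them satisfies $\operatorname{gap}(M\oplus P)>D$.

Since $M$ and $M\oplus C$ are PMs, both arcs between $D$-distant vertices have more than $D$ red edges. The goal of this section is the following proposition.

**Proposition 6.** *There is a constant $c_0$ for which the following holds. Let $M$ be a PM and $C$ an $M$-alternating cycle with $r(C)\le\lambda$. Let $1000\le D\le\lambda$ and $\kappa=\lceil c_0(\lambda/D)^5\rceil$. In time polynomial in the input size and $\kappa$, one can compute $\phi_1,\dots,\phi_\kappa:V\to[0,1]$ such that:*

1. *$\operatorname{var}_{\phi_j}(L)\le\kappa\,(1+d(M,L)/\lambda)$ for every $j$ and every PM $L$.*
2. *On any three pairwise $D$-distant vertices, some $\phi_j$ takes both values $0$ and $1$.*

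The proof has two steps. We first show that near the holes of a matching with a large gap, the graph behaves like a bipartite graph. The cycle can pass through this part in two directions, and we then separate distant passages that have the same direction. This is why the statement concerns three vertices.

### 3.1 Regions from Edmonds' Algorithm

**Definition 7.** A *region* is a family of disjoint vertex sets called *nodes*. Each node is either *outer* and of odd size, or *inner* and a single vertex. Let $L$ be a PM. An edge of $L$ that leaves some node is *regular* if it joins an inner vertex to an outer node and is the only edge of $L$ leaving that outer node. The other edges of $L$ that leave a node are *irregular*, and $\operatorname{irr}(L)$ is their number.

The regular edges pair some outer nodes with some inner vertices. By parity, every unpaired node is left by an irregular edge.

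**Lemma 8.** *Let $N$ be a matching with exactly two holes $u,v$, and let $\operatorname{gap}(N)>D>0$. There is a random region with the following properties.*

*(a) Every PM $L$ satisfies $\mathbb E\operatorname{irr}(L)=O(d(N,L)/D)$.*

*(b) Let $P_u,P_v$ be vertex-disjoint $N$-alternating paths of even length starting at $u$ and $v$, with $r(P_u)+r(P_v)<D/16$. In every outcome, all their vertices lie in nodes, and no node meets both paths.*

*Proof.* We run one phase of Edmonds' primal-dual algorithm ([3], see [15, Chapter 26]) with costs $c=c_N$, starting from $N$ and the zero dual solution. We recall it in continuous time.

The alternating forest initially consists of the outer nodes $\{u\}$ and $\{v\}$. The *rate* of an edge is the number of outer nodes it leaves minus the number of its inner ends. Its *load* is the integral of its rate over time. When an edge of positive rate has load equal to its cost, one of three things happens.

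- If one end is outside the forest, it joins as an inner vertex, and its $N$-partner joins as an outer node.
- If the edge joins two outer nodes of the same tree, the nodes on the resulting odd cycle merge into one outer node.
- If the edge joins the two trees, the process stops.

Thus no load ever exceeds the cost. If the process stops at time $T$, augmentation gives a PM whose edges have load equal to cost and which leaves every past and present outer node exactly once. There are always two more outer nodes than inner vertices, so this PM has cost $2T$. By (1), the process therefore runs beyond time $D/2$.

Each outer node $B$ has a *base*, its only vertex not matched by $N$ inside $B$. The base is the first vertex of $B$ to join the forest, at a time that we call $\alpha(B)$. It has been a base ever since. At all times, $N$ matches the inner vertices bijectively to the bases other than $u,v$, and matched vertices join simultaneously. Hence, at every time from $\alpha(B)$ until $B$ is merged into a larger node, the set $B$ contains one more outer node than inner vertices. Before time $\alpha(B)$ it contains no node.

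Choose $t\in[D/8,D/4]$ and $s\in[D/16,D/8]$ uniformly and independently. Our region consists of the nodes at time $t$ that contain a vertex which joined by time $s$. It also has two more outer nodes than inner vertices.

**Part (a).** Let $\sigma_\tau$ be the sum, over the outer nodes at time $\tau$, of the number of leaving edges of $L$ minus one. The total rate of $L$ is $2+\sigma_\tau$, so $\mathbb E\sigma_t\le 8c(L)/D$.

Fix $t$. Call an outer node at time $t$ *tight* if exactly one edge of $L$ leaves it. Any other outer node is left by at least three edges. So at most $\frac32\sigma_t$ edges of $L$ leave outer nodes that are not tight.

Let $B$ be tight. Let $L_B$ be the set of edges of $L$ that meet $B$, and let $z$ be the one vertex outside $B$ that they cover. At any time $\tau\le t$, every outer node inside $B$ is left by an edge of $L_B$. The nodes inside $B$ therefore contribute at least $1$ to the rate of $L_B$ if $\tau\ge\alpha(B)$, and $0$ otherwise. Suppose that the edge leaving $B$ was not counted in the previous paragraph. There are two cases.

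- *The vertex $z$ is in no outer node at time $t$.* Let $t'$ be the minimum of $t$ and the time at which $z$ joins. Integrating up to $t'$ gives $t'-\alpha(B)\le c(L_B)$. If $B$ is in the region and its edge is irregular, then $\alpha(B)\le s\le t'$. This has probability at most $16c(L_B)/D$.
- *The vertex $z$ is in a tight node $B'$.* Integrating the rate of $L_B\cup L_{B'}$ gives $t-\alpha(B)\le c(L_B)+c(L_{B'})$. So $B$ is in the region with probability at most $16(c(L_B)+c(L_{B'}))/D$.

Let $X$ be the number of irregular edges that leave outer nodes of the region. Each edge belongs to at most two sets $L_B$, so $\mathbb EX=O(c(L)/D)$. At most $2X$ outer nodes are unpaired, and fewer inner vertices are. Every remaining irregular edge has an unpaired inner end. Thus $\operatorname{irr}(L)\le3X$, and (a) follows from (1).

**Part (b).** The matching $L=N\oplus P_u\oplus P_v$ has two holes and cost less than $D/16$. It leaves every outer node that contains neither hole, so its total rate is always a nonnegative integer. The rate is therefore zero at some time in $[0,D/16]$ and at some time in $[D/4,D/2]$. At such a time, both holes of $L$ lie in outer nodes. Moreover, for every outer node, the number of holes of $L$ in it plus the number of edges of $L$ leaving it equals one. The same holds for $N$.

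Apply this at the earlier time, to all even prefixes of the two paths. Their ends, and so also the $N$-partners of these ends, have joined by time $s$. Hence all vertices of the paths lie in nodes of the region.

Now consider an outer node at the later time. The matchings $N$ and $L$ together have two holes or leaving edges there, and a path that meets the node accounts for both. So the node meets at most one of the paths. Nodes only grow, so the same is true at time $t$. ∎

### 3.2 Separating Distant Vertices

*Proof of Proposition 6.* Put
$$M'=M\oplus C,\qquad K=\lambda/D,\qquad \beta=D/100,\qquad \omega(L)=K+d(M,L)/D.$$
We say distant for $D$-distant. We construct random vertex sets such that any three pairwise distant vertices are separated by one of them. The expected total number of edges of a PM $L$ leaving these sets will be $O(K^4\omega(L))$.

**One region for each pair of blocks.** Cover $C$ by $O(K)$ arcs with at most $\beta$ red edges each, called blocks. We carry out the following construction for every pair of blocks $A,A'$ such that some vertex of $A$ is distant from some vertex of $A'$.

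Take an arc witnessing this, and remove its end edges if they are not in $M$. We get a segment $Q$ with $\operatorname{gap}(M\oplus Q)>D-2$. Apply Lemma 8 to $N=M\oplus Q$ with parameter $D/2$.

Walking along $C$ from a hole of $N$, in either direction, gives an $N$-alternating path until the other hole is reached. Each vertex of $A$ or $A'$ lies on such a path of even length with at most $\beta+2$ red edges. Such paths from different holes are disjoint, and $2(\beta+2)<D/32$. So part (b) gives:
$$\text{all vertices of }A\text{ and }A'\text{ lie in nodes, and no node meets both blocks.}\tag{2}$$

Part (a) gives $\mathbb E\operatorname{irr}(L)=O(\omega(L))$. Condition on the event that $\operatorname{irr}(M)+\operatorname{irr}(M')$ is at most twice its expectation. This at most doubles each $\mathbb E\operatorname{irr}(L)$, and now $\operatorname{irr}(M)+\operatorname{irr}(M')=O(K)$ in every outcome.

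**Cells and runs.** A *cell* consists of an outer node and an inner vertex joined by a regular edge of $M'$, its *middle edge*. A cell is *ordinary* if it meets $C$, contains at most $\beta$ red edges of $C$, and meets no irregular edge of $M$. A node is *special* if it meets $C$ and is in no ordinary cell. There are $O(K)$ special nodes.

Since $r(C)>\beta$, the cycle $C$ leaves every ordinary cell. So the edges of $M$ leaving its two nodes are distinct, and they are the only edges of $M\cup M'$ leaving the cell. Hence $C$ passes through the cell exactly once, going from one node to the other by the middle edge. Orient $C$, and let the *sign* of the cell record whether its outer node comes first. Two consecutive ordinary cells are joined by a regular edge of $M$, so they have the same sign.

A maximal sequence of consecutive ordinary cells can only end with a regular edge of $M$ to a special node. Each node is left by at most one regular edge of $M$, so there are $O(K)$ such sequences. Divide them between cells into $O(K)$ arcs with at most $3\beta$ red edges each. We call these arcs *runs*.

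**Claim.** *Let $J,J'$ be runs of the same sign such that some $x\in J$ and $y\in J'$ are distant. There is a random set $W$ that contains one of the two runs, avoids the other, and is left by $O(\omega(L)+\operatorname{irr}(L))$ edges of any PM $L$ in expectation.*

*Proof of the claim.* Delete from $C$ the middle edges of the cells of $x$ and $y$. One of the two resulting segments, say $Q'$, differs from the witnessing arc of $x,y$ only inside these cells. So $N'=M\oplus Q'$ has gap greater than $D-2\beta$.

Because the signs agree, one hole of $N'$ lies in an outer node $B_0$ and the other is an inner vertex $z_0$. By symmetry, assume that $B_0$ is on $J$ and $z_0$ is on $J'$. Every node on $J$ or $J'$ is left by exactly two edges of $M\cup M'\supseteq N'$. By parity, neither of them is in $N'$ for $B_0$ and $z_0$, and exactly one is in $N'$ for the other nodes.

Define a digraph on all nodes of the region as follows, where $B$ is outer and $z$ is inner.

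- There is a link $z\to B$ of length $0$ if exactly one edge of $N'$ leaves $B$ and it ends in $z$.
- There is a link $B\to z$ if $G[B\cup\{z\}]$ has a PM. Its length is the least $c_{N'}$-cost of such a PM.

Consider a directed path from $B_0$ to $z_0$. The union of its nodes contains both holes and is left by no edge of $N'$. Replacing $N'$ on this union by the matchings that define the links gives a PM whose cost is the length of the path. By (1), the distance from $B_0$ to $z_0$ exceeds $D-2\beta$.

Walking from $B_0$ along $J$ in either direction follows links, since $M$ and $M'$ supply the required matchings. The edges of these matchings outside $N'$ lie on $J$, so the length is at most $r(J)+1\le3\beta+1$. In the same way, every node on $J'$ reaches $z_0$ within length $3\beta+1$. Let $W$ be the union of the nodes at distance at most $s$ from $B_0$, with $s$ uniform in $[D/4,D/2]$. Then $W$ contains $J$ and avoids $J'$.

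Let $X$ be the number of regular edges of $L$ from an outer node $B\subseteq W$ to an inner vertex $z\notin W$. A given regular edge is counted with probability at most $4c_{N'}(L[B\cup\{z\}])/D$. Hence $\mathbb EX\le4d(N',L)/D\le4\omega(L)$.

Only $O(K)$ inner vertices have no outgoing link. Indeed, suppose that the $N'$-edge of $z\ne z_0$ is regular in $M$ or $M'$ and leads to a node that no irregular edge of $M$ or $M'$ leaves. Then at most two edges of $N'$ leave that node, and by parity exactly one does.

Thus the number of inner vertices in $W$ exceeds the number of outer nodes in $W$ by at most $O(K)$. All but $X+2\operatorname{irr}(L)$ of these outer nodes are paired by $L$ inside $W$. Consequently at most $X+2\operatorname{irr}(L)+O(K)$ regular edges leave $W$ at inner vertices. In total, at most $2X+3\operatorname{irr}(L)+O(K)$ edges of $L$ leave $W$. ◁

**The sets.** For each region, take the following sets:

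- the union of all its nodes;
- each special node;
- one set $W$ for each pair of runs to which the claim applies.

A set of the first two kinds is left by at most $1+\operatorname{irr}(L)$ edges of $L$. There are $O(K^2)$ regions and $O(K^2)$ sets for each, which gives the bound $O(K^4\omega(L))$.

Suppose that no set separates the pairwise distant vertices $x,y,w$. Consider the region for blocks containing $x$ and $y$. By (2), $x$ lies in a node, so all three vertices do. If one of them lies in a special node, then all three lie in that node, contradicting (2). So all three lie on runs. These runs are distinct, and two of them have the same sign. The corresponding set $W$ separates the two vertices, a contradiction.

**The functions.** Let $\rho(a,b)$ be the probability that some set separates $a$ from $b$. This is a pseudometric with values in $[0,1]$. It satisfies
$$\sum_{ab\in L}\rho(a,b)\le c_1K^5\bigl(1+d(M,L)/\lambda\bigr)\qquad\text{and}\qquad\rho(x,y)+\rho(y,w)+\rho(x,w)\ge2$$
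for an absolute constant $c_1$, all PMs $L$, and all pairwise distant $x,y,w$. These conditions are linear, so by Section 2 we can compute some $\rho$ that satisfies them.

Since $C\subseteq M\cup M'$, the $\rho$-length of $C$ is $O(K^5)$. Walking along $C$, choose $O(K^5)$ centers $a_j$ such that every vertex of $C$ is within $1/6$ of a center. Let $\phi_j(a)$ be the number $\frac32-3\rho(a_j,a)$, truncated to $[0,1]$.

Each $\phi_j$ is $3$-Lipschitz with respect to $\rho$, which gives property 1 when $c_0$ is large. Among three pairwise distant vertices, some two, say $x$ and $y$, have $\rho(x,y)\ge2/3$. For a center $a_j$ within $1/6$ of $x$ we get $\phi_j(x)=1$ and $\phi_j(y)=0$. This is property 2. Finally, add constant functions until there are exactly $\kappa$. ∎

### 3.3 Guessing the Cuts

We will need Proposition 6 for cycles that the algorithm does not know. The next lemma makes this possible.

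Let $H$ be a graph with a matching $N$. Call $\phi:V(H)\to[0,1]$ *$(\kappa,\lambda)$-thin* if $\operatorname{var}_\phi(N)\le\kappa$ and $\operatorname{var}_\phi(L)\le\kappa(1+d(N,L)/\lambda)$ for every PM $L$ of $H$. The thin functions form a convex set. By Section 2, a thin function with prescribed values can be found in polynomial time if there is one.

**Lemma 9.** *Given $H$, $N$ and positive integers $\kappa,\lambda,b$, one can compute in time $n^{\mathrm{poly}(\kappa+b)}$ a family $\mathcal U$ of vertex sets with the following property. Let $L^*$ be a PM with $d(N,L^*)\le\lambda$, let $T$ be a vertex set covered by at most $b$ disjoint paths in $N\cup L^*$, and let $\phi^*$ be $(\kappa,\lambda)$-thin. Then some $U\in\mathcal U$ contains $T\cap\{\phi^*=1\}$, avoids $T\cap\{\phi^*=0\}$, and is left by at most $9\kappa$ edges of $N\cup L^*$.*

*Proof.* Put $t=3\kappa+b$. For every way of prescribing the value $1$ on at most $12t+1$ vertices and $0$ on at most $12t+1$ others, compute a thin function with these values if there is one. Call these functions *basic*. Let $\mathcal U$ consist of the level sets of all averages of $O(\log t)$ basic functions.

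Order $T$ along the paths. Every thin function has variation at most $3\kappa$ on $N\cup L^*$, so its total variation along this order is at most $t$. For $i\in\{0,1\}$ let $T_i=T\cap\{\phi^*=i\}$. The *error* of $\phi$ at $a\in T_i$ is $|\phi(a)-i|$.

Let $\pi$ be a probability distribution on $T_0\cup T_1$. Greedily divide each $T_i$ into at most $12t+1$ consecutive groups such that each group, without its first vertex, has mass at most $1/(12t)$. The function $\phi^*$ shows that some basic function has error zero at all first vertices. Its error within a group is at most its variation on that group. So its expected error under $\pi$ is at most $2t/(12t)=1/6$. By the minimax theorem, there is a distribution over basic functions with expected error at most $1/6$ at every vertex of $T_0\cup T_1$.

Divide each $T_i$ again into at most $12t+1$ consecutive groups, now such that the expected variation within each group is at most $1/12$. The maximum error on a group then has expectation at most $1/4$. By Hoeffding's inequality [10] and a union bound over the groups, some average $\phi$ of $O(\log t)$ basic functions has error at most $1/3$ everywhere on $T_0\cup T_1$.

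Every level set $\{\phi>s\}$ with $1/3\le s<2/3$ contains $T_1$ and avoids $T_0$. Since $\phi$ is thin, one of them is left by at most $9\kappa$ edges of $N\cup L^*$. ∎

## 4 Exact Matching

### 4.1 Finding Small Improvements

In this section we prove Proposition 4. Put $\theta=\eta/\log_2\Lambda$. For vertices $x,y$ of a cycle $C$, let $\operatorname{dist}_C(x,y)$ be the least number of red edges on a path between them in $C$. We first select an improving cycle on which any two far apart vertices are distant.

**Lemma 10.** *Let $L$ be as in Proposition 4. There is an $M$-alternating cycle $C$ with $g(C)>0$ and $r(C)\le d(M,L)$ such that any two vertices with $\operatorname{dist}_C(x,y)=a\ge1$ are $(\theta a/4)$-distant.*

*Proof.* Let $f(x)=\theta x\log_2x$ for $x\ge1$, and $f(0)=0$. This function is nondecreasing and superadditive. On $[1,\Lambda]$ it is $1$-Lipschitz and at most $\eta x$. Some cycle of $M\oplus L$ has gain greater than $\eta$ times its number of red edges. So we can choose an $M$-alternating cycle $C$ with $g(C)>f(r(C))$ and with $r(C)$ minimum, and it has $r(C)\le d(M,L)$. By minimality and superadditivity, every PM $L_1$ with $d(M,L_1)<r(C)$ satisfies $r(L_1)-r(M)\le f(d(M,L_1))$.

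Let $P,P'$ be the arcs between $x$ and $y$, with $a=r(P)\le a'=r(P')$, and put $D=\theta a/4$. Suppose that there are PMs within distance $D$ of both $M\oplus P$ and $M\oplus P'$. Their distances from $M$ are at most $a+D$ and $a'+D$, both smaller than $r(C)$. Hence $g(P)-D\le f(a)+D$ and $g(P')-D\le f(a')+D$. Adding these gives
$$g(C)\le f(a)+f(a')+\theta a\le f(a+a'),$$
where the last step uses $a+a'\ge2a$. This contradicts the choice of $C$. ∎

*Proof of Proposition 4.* Let $C$ be given by Lemma 10 and put $M'=M\oplus C$. It suffices to find some PM with $r(M')$ red edges. Put $\kappa=\lceil c_0(64/\theta)^5\rceil$ and $b=54\kappa^2\log_2\Lambda$.

**The algorithm.** The procedure $\mathrm{Search}(Y,\lambda)$ returns a list of PMs of $G[Y]$, keeping one for each number of red edges it encounters. We output $\mathrm{Search}(V,\Lambda)$.

If $\lambda<16000/\theta$, the procedure tries all sets of red edges that differ from the red edges of $M[Y]$ in at most $2\lambda+2$ edges. It completes each to a PM of $G[Y]$ by blue edges when possible.

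Otherwise it applies Lemma 9 to $G[Y]$ and $M[Y]$ with parameters $2\kappa,4\lambda,b$. It then does the following for all $U_1,\dots,U_\kappa\in\mathcal U$ and all matchings $F$ of $G[Y]$ with $|F|\le18\kappa^2$.

1. Partition $Y\setminus V(F)$ according to membership in $U_1,\dots,U_\kappa$.
2. Call $\mathrm{Search}(Y',\lambda/2)$ for each nonempty part $Y'$.
3. Combine $F$ with one returned matching from each part. The subset sum dynamic program gives one combination for every attainable number of red edges.

**Running time.** Each call takes $n^{\mathrm{poly}(1/\theta)}$ steps and makes at most that many recursive calls. The depth is at most $\log_2\Lambda\le1/\theta$. So the total time is $n^{\mathrm{poly}(1/\theta)}$.

**Correctness.** Say that a call $(Y,\lambda)$ at depth $i$ is *valid* if:

- no edge of $M'$ leaves $Y$;
- at most $54\kappa^2i$ edges of $M$ leave $Y$;
- $V(C)\cap Y$ is covered by two arcs with at most $\lambda$ red edges each.

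The first call is valid. We show by induction on $\lambda$ that a valid call returns a matching with $r(M'[Y])$ red edges.

Outside the two covering arcs, $C$ consists of at most two further arcs, whose interior vertices are not in $Y$. So $d(M[Y],M'[Y])\le2\lambda+2$, which settles the base case.

For the inductive step, let $G'$ be the union of $G[Y]$ and $C$. Both $M$ and $M'$ restrict to PMs of $G'$. On each further arc with more than $\lambda$ red edges, recolor all but $\lambda$ of them blue. This changes no edge of $G[Y]$, and $C$ now has at most $4\lambda$ red edges.

Let $x,y\in V(C)\cap Y$ have $\operatorname{dist}_C(x,y)\ge\lambda/4$ in the original coloring. We check that they are $D$-distant in $G'$ for $D=\theta\lambda/16$. Let $P$ be the arc that witnesses Lemma 10 for them in $G$. Suppose that a PM $L_1$ of $G'$ is within distance $D$ of $M\oplus P$ in the new coloring. The interior vertices of a recolored arc have degree two in $G'$ and differ from $x$ and $y$. So each of $L_1$ and $M\oplus P$ agrees with $M$ on that whole arc or with $M'$ on that whole arc. They make the same choice, because $\lambda>D$. Hence their distance is also at most $D$ in the original coloring. Extending $L_1$ by edges of $M$ to all of $G$ contradicts the choice of $P$.

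Apply Proposition 6 to $G'$ and $C$ with parameters $4\lambda$ and $D$, obtaining $\phi_1,\dots,\phi_\kappa$. Any PM $L_1$ of $G[Y]$ extends by edges of $M'$ to a PM of $G'$ at distance at most $d(M[Y],L_1)+4\lambda$ from $M$. So the restriction of each $\phi_j$ to $Y$ is $(2\kappa,4\lambda)$-thin.

The cycle $C$ leaves $Y$ only by edges of $M$. Hence $T=V(C)\cap Y$ is covered by at most $b$ disjoint paths in $M[Y]\cup M'[Y]$. For each $j$, take the set $U_j$ that Lemma 9 provides for $\phi_j$, $T$ and $L^*=M'[Y]$. Let $F$ consist of the edges of $M'[Y]$ that leave some $U_j$. Then $|F|\le18\kappa^2$, so the algorithm tries this choice.

Let $Y'$ be one of the resulting parts. No edge of $M'$ leaves it. An edge of $M$ leaving it must leave $Y$, or leave some $U_j$ inside $Y$, or meet $V(F)$. At most $54\kappa^2$ edges are of the last two kinds.

By property 2 of Proposition 6, $Y'$ has no three vertices of $C$ at pairwise $\operatorname{dist}_C$ at least $\lambda/4$. So all of $V(C)\cap Y'$ is within $\lambda/4$ of at most two vertices, and it is covered by two arcs with at most $\lambda/2$ red edges each. Thus every call $(Y',\lambda/2)$ is valid. By induction, step 3 finds a matching with $r(F)+\sum_{Y'}r(M'[Y'])=r(M'[Y])$ red edges. ∎

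### 4.2 Approximation Algorithms

An arc with a large gain gives either a small improvement or many distant vertices.

**Lemma 11.** *Let $M$ be a PM, $q$ a positive integer, and $P$ an arc of an $M$-alternating cycle with $g(P)\ge5q$. Let $S$ contain an end of every red edge of $P\setminus M$. In polynomial time one can find either*

*(a) a PM $L$ with $q/2\le r(L)-r(M)\le6q$ and $d(M,L)\le r(P)+q/2$, or*

*(b) disjoint sets $X_1,X_2,X_3\subseteq S\cap V(P)$ of size $q$ such that vertices from different sets are $(q/2)$-distant.*

*Proof.* For $1\le i\le5q$, let $e_i$ be the edge at which the gain of a prefix of $P$ first reaches $i$. These are disjoint red edges of $P\setminus M$. Choose an end $x_i\in S$ of each. The prefix ending at $x_i$ has gain $i-1$ or $i$.

Let $X_1,X_2,X_3$ consist of the $x_i$ with $i$ in $[1,q]$, $[2q+1,3q]$ and $[4q+1,5q]$, respectively. A subarc $P'$ of $P$ between vertices of different sets has gain between $q$ and $5q$. If $\operatorname{gap}(M\oplus P')\le q/2$ for one of these subarcs, a nearest PM satisfies (a). Otherwise (b) holds. ∎

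**The common algorithm.** Given a graph $H$, vertex sets $U_1,\dots,U_\kappa$ and a matching $F$, the corresponding *split* of $H$ is obtained by deleting every edge outside $F$ that meets $V(F)$ or leaves some $U_j$. Each component of the split is a single edge of $F$ or is separated by no $U_j$.

Both theorems use the following procedure, with $\mu=k$ for Theorem 1 and $\mu=\nu$ for Theorem 2. It is first called on $H=G$. The integer $q$, the improvement step and the list of splits are specified in the two proofs.

> **Approx$(H)$**
>
> 1. Compute a PM $M$ of $H$ with the fewest red edges. Return if there is none or if $r(M)>k$.
> 2. While $r(M)<k-\varepsilon\mu$ and the improvement step finds a PM $L$ of $H$ with $r(M)<r(L)\le k$, set $M\leftarrow L$.
> 3. If $r(M)\ge k-\varepsilon\mu$, output $M$ and halt.
> 4. Otherwise the call is *stuck*. If its depth is less than $2\mu^2/q^2$, call Approx on each split of $H$ in the list.

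Any output has the required number of red edges, so we must show that there is an output. Fix a PM $M^*$ with $r(M^*)=k$ and a set $S$ of at most $2\mu$ vertices. Call a split of $H$ *good* if:

- it contains $M^*$; and
- there are three disjoint $q$-subsets of $S$, all in one component of $H$, such that no component of the split meets all three.

A good split separates each of these $3q$ vertices from at least $q$ of the others. So it decreases the number of ordered pairs of vertices of $S$ in a common component by at least $3q^2$. This number is at most $4\mu^2$, so a sequence of good splits has length at most $4\mu^2/(3q^2)$. It therefore suffices to prove that **every stuck call with $M^*\subseteq E(H)$ has a good split in its list.**

*Proof of Theorem 1.* Let $q=\lfloor\varepsilon^2k/40\rfloor$. If $q<2000$, then $k=O(\varepsilon^{-2})$ and we solve EM exactly. Otherwise $q>\varepsilon^2k/80$. Let $S$ be the set of ends of the red edges of $M^*$. The algorithm does not need to know $S$.

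The improvement step runs Proposition 4 with $\eta=\varepsilon/160$ and with $\Lambda$ the least power of two that is at least $k$. For the splits, put $\kappa=\lceil c_0(4k/q)^5\rceil=O(\varepsilon^{-10})$ and apply Lemma 9 to $H$ and $M$ with parameters $\kappa,2k,1$. We list the splits for all $U_1,\dots,U_\kappa\in\mathcal U$ and all matchings $F$ with $|F|\le9\kappa^2$. The depth is $O(\varepsilon^{-4})$, so there are $n^{\mathrm{poly}(1/\varepsilon)}$ calls. Each makes at most $k$ improvement steps, which gives the running time.

Consider a stuck call with $M^*\subseteq E(H)$. Since $r(M)<(1-\varepsilon)k$, Proposition 4 implies that
$$r(L)-r(M)\le\eta\,d(M,L)\quad\text{for every PM }L\text{ of }H\text{ with }d(M,L)\le\varepsilon k.\tag{3}$$

The set $M\oplus M^*$ has at most $2k$ red edges and total gain greater than $\varepsilon k$. So it contains a cycle $C$ with $g(C)>\varepsilon r(C)/2$. By (3), $r(C)>\varepsilon k$. Divide $C$ into at most $4r(C)/(\varepsilon k)$ edge-disjoint arcs with at most $\varepsilon k/2$ red edges each. One of them, $P$, has gain greater than $\varepsilon^2k/8\ge5q$.

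Apply Lemma 11 to $P$. Outcome (a) would contradict (3), because $r(P)+q/2\le\varepsilon k$ and $q/2>\eta\varepsilon k$. So we obtain sets $X_1,X_2,X_3$.

Proposition 6, with $\lambda=2k$ and $D=q/2$, gives $(\kappa,2k)$-thin functions $\phi_1,\dots,\phi_\kappa$. For each $j$, let $U_j$ be the set that Lemma 9 provides for $\phi_j$, $T=V(C)$ and $L^*=M^*$. Let $F$ consist of the edges of $M^*$ that leave some $U_j$. This split is in the list and contains $M^*$. Every triple in $X_1\times X_2\times X_3$ is separated by some $U_j$, so the split is good. ∎

*Proof of Theorem 2.* Let $q=\lfloor\varepsilon\nu/6\rfloor$. If $q<2000$, then $k\le\nu=O(1/\varepsilon)$ and we solve EM exactly. Otherwise let $S$ be the vertex set of a maximum red matching. It contains an end of every red edge.

The improvement step computes a PM $M^+$ of $H$ with the most red edges. If $r(M^+)<k$, then $H$ does not contain $M^*$ and we abandon the call. Otherwise $M\oplus M^+$ contains a cycle $C$ of positive gain, and $r(C)\le2\nu$. If $g(C)\le\varepsilon\nu$, the step returns $M\oplus C$. If not, it applies Lemma 11 to $C$ minus one edge of $M$. In outcome (a) it returns $L$, which is allowed because $6q\le\varepsilon\nu$.

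A stuck call has therefore reached outcome (b). Compute the functions of Proposition 6 for $C$, with $\lambda=2\nu$ and $D=q/2$, so that $\kappa=O(\varepsilon^{-5})$. List all splits in which each $U_j$ is a level set $\{\phi_j>s_j\}$ with $0\le s_j<1$, and $|F|\le2\kappa^2$.

If $H$ contains $M^*$, then $d(M,M^*)\le2\nu$ gives $\operatorname{var}_{\phi_j}(M^*)\le2\kappa$. So each $U_j$ can be chosen such that at most $2\kappa$ edges of $M^*$ leave it. Taking all these edges as $F$ gives a good split, by property 2 of Proposition 6.

There are $n^{O(\kappa^2)}$ splits per call and the depth is $O(\varepsilon^{-2})$. The running time is $n^{O(\varepsilon^{-12})}$. ∎

For weights we use the rounding and subdivision argument of [4, 9].

*Proof of Corollary 3.* Delete all edges heavier than $W$. Put $\gamma=\varepsilon W/n$ and $w'(e)=\lfloor w(e)/\gamma\rfloor\le n/\varepsilon$. Every PM $M$ satisfies
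$$w(M)-\varepsilon W/2\le\gamma w'(M)\le w(M).$$
Replace each edge $e$ by a path with $2w'(e)+1$ edges. Color $w'(e)$ of the edges in odd positions red and all others blue. The PMs of the new graph correspond to those of the old one, and their number of red edges equals their $w'$-weight.

Run the algorithm of Theorem 1 with accuracy $\varepsilon/2$ for every $k\le n/\varepsilon$, and keep the output whose weight is closest to $W$. One value of $k$ is the $w'$-weight of a PM of weight $W$. For that value the output $M$ satisfies $(1-\varepsilon/2)^2W\le w(M)\le(1+\varepsilon/2)W$. ∎

## 5 Conclusion and Open Problems

We have shown that on every graph the number of red edges of a perfect matching can be approximated from below to any fixed relative accuracy in deterministic quasi-polynomial time, and to within $\varepsilon n$ in polynomial time. Two stronger statements remain open.

The first is a polynomial time version of Theorem 1. Proposition 4 is its only superpolynomial ingredient, so it would suffice to prove that proposition with a polynomial running time for fixed $\eta$. On bipartite graphs the cycle search of [4] can take its place, and our algorithm is then polynomial for fixed $\varepsilon$.

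The second is an exact deterministic algorithm for general graphs in polynomial, or even quasi-polynomial, time. Our violation $k/\log^ck$ cannot be improved to $k^{1-\delta}$, for any fixed $\delta>0$, without giving a quasi-polynomial one. Indeed, subdividing the red edges multiplies all red counts by any chosen integer $T$. For $T>k^{1/\delta}$, a violation of at most $(kT)^{1-\delta}<T$ must be zero.
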